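\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\baselineskip 18pt

\title{Compact perturbations without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an operator on a separable Hilbert space, whose essential spectrum is path connected and has an interior point, admits a compact perturbation with no non-trivial invariant subspace unless a non-zero index prevents it. When the spectrum and the essential spectrum coincide, the perturbation can be taken of arbitrarily small norm. We obtain the same conclusion for diagonal operators on any Banach space with a subsymmetric basis, in particular on $\ell_p$ and $c_0$.
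\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An operator is \emph{transitive} if it has no non-trivial closed invariant subspace. Enflo \cite{E87} and Read \cite{R84} found the first transitive operators, on non-reflexive Banach spaces. A transitive operator on Hilbert space was constructed only recently, in \cite{C26}; see \cite{T26} for an exposition and \cite{Lp26} for the reflexive $L^p$ spaces.

Much of the earlier work asked whether a small perturbation can \emph{create} invariant subspaces. Brown and Pearcy \cite{BP71} showed that every Hilbert space operator acquires one of infinite dimension and codimension after a compact perturbation. Following \cite{APTT09} and \cite{PT13}, Tcaciuc \cite{T19} proved that rank one is enough, on every complex Banach space. Here we take up the opposite question: \emph{which operators lose all their invariant subspaces after a compact perturbation?}

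There are two classical obstructions. If the essential spectrum of $T$ is disconnected, or if some $T-z$ is semi-Fredholm of non-zero index, then every compact perturbation of $T$ has an invariant subspace. Our main result says that for a large class of essential spectra there is no other obstruction, whatever the structure of $T$.

\begin{theorem}\label{hilbert}
Let $T$ be a bounded operator on a separable complex Hilbert space, and suppose that $\sigma_e(T)$ is path connected and has non-empty interior. Then $T+K$ is transitive for some compact $K$ if and only if $\ind(T-z)=0$ whenever $T-z$ is semi-Fredholm. If in addition $\sigma(T)=\sigma_e(T)$, then $\norm{K}$ can be taken arbitrarily small.
\end{theorem}

The proof also works outside Hilbert space.

\begin{theorem}\label{banach}
Let $X$ be a complex Banach space with a subsymmetric basis, and let $T$ be a diagonal operator on $X$ whose spectrum is path connected and has non-empty interior. Then for every $\veps>0$ there is a compact $K$ with $\norm{K}<\veps$ such that $T+K$ is transitive.
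\end{theorem}

Theorem \ref{banach} applies to $\ell_p$ for $1\le p<\infty$, to $c_0$, and to the separable Orlicz and Lorentz sequence spaces. In Theorem \ref{hilbert} one cannot ask for $K$ of finite rank, or even of trace class: Guo, Jiang, Wang and Zhu \cite{GJWZ26} proved that every trace class perturbation of a subnormal operator has an invariant subspace.

The closest earlier result is due to Badea \cite{B26}, who found transitive operators arbitrarily near any infinite amplification of a nilpotent matrix. Those perturbations are necessarily non-compact. From \cite{C26} and \cite{B26} we take the plan of building a tower of nilpotent Jordan blocks by rapidly decreasing perturbations, spreading each block over many copies called slots, and carrying polynomials up the tower. In those papers the copies are direct summands, which a compact perturbation of a given operator need not contain. We hide them instead as subquotients of nearly diagonal matrices, using a form of Berg's gradual exchange technique \cite{B74}. To keep the essential norms of the polynomials bounded, we push the eigenvalues of each new piece just outside the spectrum, and then bring them back along an arc. Moving eigenvalues by small perturbations is an idea from the theory of limits of nilpotent operators, see \cite{H89}.

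Our results fall short of a complete characterization. They say nothing about essential spectra with empty interior, and they do not decide whether a Hilbert--Schmidt perturbation of a normal operator can be transitive.

Section \ref{matrices} contains the finite dimensional tools, and Section \ref{main} contains the construction and the proofs of both theorems.

\section{Definitions and Preliminaries}\label{def}

All spaces are complex. We write $\sigma_e(T)$ for the set of $z$ such that $T-z$ is not Fredholm, $\norm{T}_e$ for the essential norm, and $\norm{p}_\Sigma=\sup_\Sigma\abs{p}$. For a matrix $L$, the sum of the moduli of its entries is denoted by $\abs{L}$.

An operator $S$ on a finite dimensional space is a \emph{Jordan block at $\tau$} if $S-\tau$ is nilpotent and cyclic. Its invariant subspaces form a chain. Hence, if $G$ is invariant and $y\notin G$, then
\begin{equation}\label{chain}
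G\subseteq\{q(S)y : q\text{ a polynomial with } q(\tau)=0\}.
\end{equation}

We need two classical theorems on Hilbert space operators. The first is the theorem of Apostol, Foia\c{s} and Voiculescu on quasitriangularity. The second is a special case of a theorem of Apostol.

\begin{theorem}\cite{AFV73}\label{afv}
Suppose that $\ind(R-z)\ge0$ whenever $R-z$ is semi-Fredholm, and let $\delta>0$. Then every finite dimensional subspace lies in a finite dimensional subspace $E$ with $\norm{(I-P_E)RP_E}<\delta$.
\end{theorem}

\begin{theorem}\cite{A76}, \cite[Theorem 3.48]{H89}\label{apostol}
Suppose that $\ind(R-z)=0$ whenever $R-z$ is semi-Fredholm, and that every point of $\sigma(R)$ is within $\delta>0$ of $\sigma_e(R)$. Then $\sigma(R+K)=\sigma_e(R)$ for some compact $K$ with $\norm{K}<2\delta$.
\end{theorem}

From now on $T$ is an operator on $X$ whose spectrum $\Omega$ is path connected and has non-empty interior. We treat two cases together.
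\begin{itemize}
\item[(H)] $X$ is a separable Hilbert space, and $T-z$ is not semi-Fredholm for any $z\in\Omega$.
\item[(B)] $X$ has a subsymmetric basis, and $T$ is diagonal.
\end{itemize}
In case (B) we renorm $X$ so that the basis is normalized, $1$-unconditional, and isometrically equivalent to its subsequences \cite[Section 3.a]{LT77}.

An \emph{admissible} subspace $F$ is any finite dimensional subspace in case (H), and the span of finitely many basis vectors in case (B). We write $P_F$ for the orthogonal or the coordinate projection, $F^\perp=\ker P_F$, and $S_F=P_FS|_F$. A \emph{block} is an admissible subspace with an ordered basis: an orthonormal one in case (H), the natural one in case (B). All blocks of length $n$ are isometrically identified with one normed space $\CC^n$. A block lies \emph{beyond} $F$ if it is orthogonal to $F$ in case (H), and if its indices exceed those of $F$ in case (B).

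\begin{definition}
A \emph{section} is a pair $(S,F)$ such that $S-T$ is compact, $F$ is admissible, $F^\perp$ is invariant for $S$, and $\sigma(S|_{F^\perp})=\Omega$. In case (B) we also require that $F$ is invariant and that $S=T$ on $F^\perp$.
\end{definition}

For a section, $P_F\,p(S)=p(S_F)P_F$ for every polynomial $p$. We may change $S_F$ arbitrarily and still have a section. The next lemma lets us enlarge $F$.

\begin{lemma}\label{enlarge}
Let $(S,F)$ be a section. Each of the following can be achieved by an arbitrarily small compact perturbation that leaves $P_FS$ unchanged.
\begin{enumerate}
\item[(a)] For a given admissible $F_1$, there is a section $(S,F\oplus E)$ with $F_1\subseteq F\oplus E$ and $\sigma(S_E)\subseteq\Omega$.
\item[(b)] For a given diagonal matrix $\Delta$ with entries in $\Omega$, there is a block $Z$ beyond $F$ such that $(S,F\oplus Z)$ is a section and $S_{F\oplus Z}=S_F\oplus\Delta$.
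\end{enumerate}
\end{lemma}

\begin{proof}
In case (B) this is clear, since $\Omega$ has no isolated points. In case (H) put $R=S|_{F^\perp}$. Then $R-z$ is invertible off $\Omega$ and is not semi-Fredholm on $\Omega$.

For (a), Theorem \ref{afv} applied to $R^*$ gives $E\supseteq(I-P_F)F_1$ with $P_ER(I-P_E)$ small. Delete this corner. By upper semicontinuity of the spectrum, both diagonal corners of $R$ have their spectra close to $\Omega$. Move the eigenvalues on $E$ into $\Omega$ by changing the diagonal of a Schur form, and apply Theorem \ref{apostol} to the other corner.

For (b), let $\mu_i$ be the entries of $\Delta$. No $R^*-\bar\mu_i$ is bounded below on a subspace of finite codimension. So there are orthonormal $u_i\in F^\perp$, orthogonal to $SF$, with $(R^*-\bar\mu_i)u_i$ small. Let $Z$ be their span. Replace $P_ZR$ by $\Delta P_Z$, and apply Theorem \ref{apostol} on $(F\oplus Z)^\perp$.
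\end{proof}

After a translation and a dilation we assume that $\Omega$ contains the disc $\{\abs{z}\le2\}$. We fix a point $\lambda\in\Omega$ of maximal modulus, and a simple arc $\gamma\subseteq\Omega$ from $0$ to $\lambda$.

\section{Matrices close to a diagonal matrix}\label{matrices}

Call a matrix $V$ on $\CC^n$ \emph{monotone} if $Ve_i=c_ie_{\pi(i)}$ on some set of indices and $Ve_i=0$ on the rest, where $\abs{c_i}\le1$ and $\pi$ is strictly increasing. Let $\norm{\cdot}_\sharp$ be the norm whose unit ball is the convex hull of the monotone matrices. It is submultiplicative, and it dominates the operator norm on a block. With the lexicographic order on direct sums and tensor products,
\begin{equation}\label{sharp}
\norm{R_1\oplus\dots\oplus R_k}_\sharp\le\max_i\norm{R_i}_\sharp,\qquad \norm{L\otimes R}_\sharp\le\abs{L}\,\norm{R}_\sharp .
\end{equation}
The first inequality holds because a direct sum of convex combinations is a convex combination of direct sums. A cyclic shift is a sum of two monotone matrices. So cyclic shifts, and their mean, the averaging projection, have $\sharp$-norm at most $2$.

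We begin by showing that eigenvalues can be moved along any connected set.

\begin{lemma}\label{move}
Let $S$ act on a finite dimensional normed space $V$, with invariant subspaces $G_0\subseteq\dots\subseteq G_k=V$. Let $\Sigma\supseteq\sigma(S)$ be connected, let $\tau\in\Sigma$, and let $\delta>0$. There are a block $Z=Z_0\oplus\dots\oplus Z_k$, a diagonal matrix $\Delta$ on $Z$ with entries in $\Sigma$, and a Jordan block $S'$ at $\tau$ on $V\oplus Z$, such that $\norm{S'-S\oplus\Delta}<\delta$ and each
$$G_j'=G_j\oplus Z_0\oplus\dots\oplus Z_j$$
is invariant for $S'$. Here $V\oplus Z$ carries the maximum norm.
\end{lemma}

\begin{proof}
Claim: there are a matrix $R$ on some $\CC^n$ with $\norm{R}_\sharp\le49$, and a nilpotent $N$ on $\CC\oplus\CC^n$, with $\norm{N-1\oplus R}$ as small as we wish.

Let $n=2h-1$ and $t_i=1-\abs{i-h}/h$, so that $\sum t_i^2\ge n/3$. Let $J$ be the nilpotent forward shift on $\CC^n$, and put
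$$a=\Bigl\lVert\sum e_i\Bigr\rVert,\qquad u=\frac1a\sum t_ie_i,\qquad \phi(v)=a\,\frac{\sum t_iv_i}{\sum t_i^2}.$$
The bound on the averaging projection gives $a\sum\abs{v_i}\le2n\norm{v}$. Hence $\phi(u)=1$, $\norm{u}\le1$, $\norm{\phi}\le6$, $\norm{Ju-u}\le1/h$ and $\norm{\phi J-\phi}\le6/h$. The projection $\Pi v=v-\phi(v)u$ has $\norm{\Pi}_\sharp\le7$. Define $\alpha v=(\phi(v),\Pi v)$ and $\beta(c,v)=cu+\Pi v$. Since $\beta\alpha=I$, the operator
$$N=\alpha J\beta=\begin{pmatrix}\phi(Ju)&\phi J\Pi\\ \Pi Ju&\Pi J\Pi\end{pmatrix}$$
is nilpotent. It is within $O(1/h)$ of $1\oplus\Pi J\Pi$, and the Claim follows.

We first make the spectrum equal to $\{\tau\}$, ignoring the other requirements. Choose a finite subset of $\Sigma$ that contains $\sigma(S)$ and $\tau$, and that becomes a connected graph when points at distance less than $\delta/100$ are joined. Put the current operator in triangular form. Take a diagonal entry $\mu$ at maximal graph distance from $\tau$, and a neighbour $\mu'$ that is closer to $\tau$. Adjoin a block $\CC^n$, and replace the entry $\mu$ by the matrix $\mu'+(\mu-\mu')N$. One eigenvalue $\mu$ has now been replaced by several eigenvalues $\mu'$. Up to an arbitrarily small error, we have only added the direct summand $\mu'+(\mu-\mu')R$. After finitely many such moves the spectrum is $\{\tau\}$. By \eqref{sharp}, the terms $(\mu-\mu')R$ have a direct sum of norm less than $\delta/2$, and the other errors can be made to sum to less than $\delta/2$.

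In general, write $S$ in block triangular form along the $G_j$, and treat each diagonal block in this way with a smaller $\delta$. Refine the $G_j'$ to a complete invariant flag. In a basis adapted to this flag, an arbitrarily small change makes all entries next to the diagonal non-zero, which gives a Jordan block.
\end{proof}

Next we realize a small nilpotent matrix as a subquotient of a nearly diagonal one. It is essential that the constant $8$ below depends on neither $d$ nor $\delta$.

\begin{lemma}\label{slot}
Let $A$ be a nilpotent $d\times d$ matrix with $\abs{A}\le1/4$, and let $\delta>0$. There are a block $U$, a matrix $W$ on $U$ within $\delta$ in $\sharp$-norm of a diagonal matrix with entries in the closed unit disc, a $W$-invariant subspace $O$, and linear maps $\iota:\CC^d\to U$ and $\ell:U\to\CC^d$, such that
$$\ell\iota=I,\qquad \ell(O)=0,\qquad\ran(W\iota-\iota A)\subseteq O,\qquad\norm{\iota e_1}\ge1,$$
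and $\norm{\iota L\ell}_\sharp\le8\abs{L}$ for every $d\times d$ matrix $L$.
\end{lemma}

\begin{proof}
Take large integers $M\ge2$ and $h\ge d$. Put $n=(M+2)h$ and $\omega=e^{2\pi i/n}$. For $-h\le k<(M+1)h$, let $\chi_k=(\omega^{jk})_j\in\CC^n$ and $\rho_k=1-k/(Mh)$. For $0\le a\le M$ let $r_a=1-a/M$. On $\CC^{M+1}\otimes\CC^n$ consider the diagonal matrix $D(e_a\otimes v)=r_ae_a\otimes\chi_1v$, where products of vectors are pointwise. Let $\varphi(t)=\max(1-\abs{t},0)$, and define $C_a$ on $\CC^n$ by $C_a\chi_k=c_a(k)\chi_k$, where
$$c_a(k)=\rho_k\,\varphi\Bigl(\frac{k+1}h-a\Bigr)-r_a\,\varphi\Bigl(\frac kh-a\Bigr).$$
Put
$$W_0(e_b\otimes v)=D(e_b\otimes v)+\sum_{\abs{a-b}\le1}e_a\otimes\chi_1C_av .$$

To estimate $W_0-D$, let $g(t)=t\varphi(t)$ and write
$$c_a(k)=\rho_k\Bigl[\varphi\Bigl(\frac{k+1}h-a\Bigr)-\varphi\Bigl(\frac kh-a\Bigr)\Bigr]-\frac1M\,g\Bigl(\frac kh-a\Bigr).$$
A multiplier $c(k)=\sum_l b_l\omega^{lk}$ is a combination of cyclic shifts, so its $\sharp$-norm is at most $2\sum\abs{b_l}$. The first term above has at most $2h$ non-zero values, each of modulus at most $2/h$. By the Cauchy--Schwarz inequality and Parseval's identity it has $\sum\abs{b_l}\le(8/h)^{1/2}$. For the second term, extend $g$ with period $M+2$. Since $\hat g(s)=O((1+s^2)^{-1})$, the moduli of the Fourier coefficients of this extension have a sum bounded independently of $M$. By \eqref{sharp}, $\norm{W_0-D}_\sharp=O(h^{-1/2}+M^{-1})$, which we make less than $\delta$.

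For $0\le k\le Mh$ let $m_k=\sum_a\varphi(k/h-a)\,e_a\otimes\chi_k$. If $c_a(k)\neq0$, then $\sum_{\abs{b-a}\le1}\varphi(k/h-b)=1$. It follows that $W_0m_k=\rho_km_{k+1}$ for $k<Mh$, and that $W_0m_{Mh}=0$. For $0\le k<d$ define
$$\psi_k\Bigl(\sum_ae_a\otimes v_a\Bigr)=\frac1{\rho_0\cdots\rho_{k-1}}\cdot\frac1n\sum_j\bigl(v_0(j)+v_1(j)\bigr)\omega^{-jk}.$$
Then $\psi_k(W_0^jm_0)=\delta_{jk}$ for all $j\ge0$. Since $\rho_i\ge1/2$ for $i<d$, the rank one map $u\mapsto\psi_k(u)m_0$ has $\sharp$-norm at most $4\cdot2^k$.

Finally let $U=\CC^d\otimes\CC^{M+1}\otimes\CC^n$, and put
$$W=I\otimes W_0,\qquad\iota v=v\otimes m_0,\qquad\ell(v\otimes u)=\sum_{k<d}\psi_k(u)A^kv .$$
Then $\ell W^j\iota=A^j$ for all $j\ge0$. Hence $\ell$ vanishes on the invariant subspace $O$ generated by $\ran(W\iota-\iota A)$. By \eqref{sharp}, $\norm{\iota L\ell}_\sharp\le\sum_k4\cdot2^k\abs{LA^k}\le8\abs{L}$.
\end{proof}

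The last lemma supplies the polynomials.

\begin{lemma}\label{poly}
Let $\lambda'=t\lambda$ with $t>1$, let $m\ge1$, and let $q$ be a polynomial with $q(\lambda')=0$. Put
$$q^{[n]}(z)=q(z)\bigl(1-(1-(z/\lambda')^n)^m\bigr).$$
As $n\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] $q^{[n]}\to0$ uniformly on $\Omega\cup[\lambda,\lambda']$.
\item[(b)] Suppose that $\sigma(S)=\Omega\cup\{\lambda'\}$, that $Q$ is the Riesz projection at $\lambda'$, and that $(S-\lambda')^mQ=0$. Then $q^{[n]}(S)\to q(S)Q$ in norm.
\item[(c)] Fix $C>0$ and $\abs{\lambda}<s<\abs{\lambda'}$. Then $\norm{q^{[n]}(R')}\to0$ uniformly over the Hilbert space operators $R'=\left(\begin{smallmatrix}\Delta&0\\L&R\end{smallmatrix}\right)$ in which $\Delta$ is diagonal with entries in $\Omega\cup[\lambda,\lambda']$, $\norm{L}\le C$, and $\norm{R^k}\le Cs^k$ for all $k$.
\end{enumerate}
Moreover:
\begin{enumerate}
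\item[(d)] For every $d\ge1$ and every polynomial $r$ with $\abs{r(0)}<1$, there is a polynomial $p\equiv r\pmod{z^d}$ with $p(\lambda)=0$ and $\norm{p}_\gamma\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the segment, the second factor of $q^{[n]}$ lies in $[0,1]$. It tends to $0$ uniformly on every disc $\{\abs{z}\le s\}$ with $s<\abs{\lambda'}$, and it is congruent to $1$ modulo $(z-\lambda')^m$. This gives (a) and (b).

The class in (c) is closed under countable direct sums, so it is enough to treat a single $R'$. Choose $s<s'<\abs{\lambda'}$, and let $\Delta_1$ consist of the entries of modulus greater than $s'$. The spectra of $\Delta_1$ and $R$ are disjoint. So $R'$ is similar to $\Delta_1\oplus R''$, where $R''$ has spectral radius at most $s'$, and (c) follows.

For (d), choose $r_1\equiv r\pmod{z^d}$ with $r_1(\lambda)=0$. Choose $f\in C(\gamma)$ with $\norm{f}_\gamma<1$ and $f=r_1$ near both ends of $\gamma$. By Mergelyan's theorem, the continuous function $(f-r_1)/(z^d(z-\lambda))$ can be approximated on $\gamma$ by a polynomial $g$. Take $p=r_1+z^d(z-\lambda)g$.
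\end{proof}

\section{Every non-zero vector can be made cyclic}\label{main}

\begin{definition}
A \emph{stage} $(T_0,F,Y,\cP)$ consists of
\begin{itemize}
\item a section $(T_0,F)$ such that $N=(T_0)_F$ is a Jordan block at $0$;
\item a linear bijection $Y:F\to\ell_1^d$ with $\norm{Y}<1$ and $\abs{YNY^{-1}}<1/4$;
\item a finite set $\cP$ of polynomials vanishing at $\lambda$.
\end{itemize}
\end{definition}

We pass from one stage to the next with a tolerance $0<\delta\le1/10$, and we use the following notation. A block $U_1\oplus\dots\oplus U_k$ beyond $F$ will consist of $k$ copies, the \emph{slots}, of a block given by Lemma \ref{slot} for $A=YNY^{-1}$. We denote by $O_s,\iota_s,\ell_s$ the objects belonging to $U_s$, and we extend $\ell_s$ to $X$ by composing it with $P_{U_s}$. We take $k$ so large that $2^{2-k}\norm{\iota}\le\delta$, where $\iota$ acts on $\ell_1^d$. For $x\in X$ and $e\in F$, put
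$$\xi_s(x)=\ell_sx+2^{1-s}YP_Fx,\qquad\kappa_j(e)=\sum_{s=j}^k2^{1-s}\iota_sYe .$$
We say that $j$ is \emph{active} for $x$ if $\norm{\xi_j(x)}_1\ge\eta$, where $\eta=\delta/(4k\norm{\iota})$.

The three parts of the next proposition will be used to start, to continue, and to stop the approximation of a vector $e$ by vectors $p(T+K)x$.

\begin{proposition}\label{step}
Let $(T_0,F,Y,\cP)$ be a stage, let $F_1$ be admissible, and let $\veps>0$. There is a stage $(T_+,F_+,Y_+,\cP_+)$ such that $\norm{T_+-T_0}<\veps$, $F+F_1\subseteq F_+$, and the first $d$ coordinates of $Y_+$ are given by $YP_F$. There are also slots as above and a block $Z'$ beyond $F$, all inside $F_+$, a diagonal matrix $\Delta$ on $Z'$, and $\veps_+>0$, with the following properties.

Suppose that $\norm{x}\le1$, that $j$ is active for $x$, and that $e\in F$ with $\norm{e}\le2$. Put $\tilde e=e-\kappa_j(e)$.
\begin{enumerate}
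\item[(i)] Some $p_+\in\cP_+$ satisfies $\norm{p_+}_\gamma\le1$ and $\norm{P_{F_+}p_+(T_+)x-\tilde e}\le10\delta$.
\end{enumerate}
Suppose in addition that $e=P_F\,p(T_0)x$ with $p\in\cP$.
\begin{enumerate}
\item[(ii)] Some $p_+\in\cP_+$ satisfies $\norm{p_+-p}_\gamma\le2\delta$, $\norm{(p_+-p)(T)}_e\le2\delta$, $\norm{p_+(\Delta)}\le\norm{p}_\gamma+1$, and
$$\norm{P_{F_+}p_+(T_+)x-\tilde e-p_+(\Delta)P_{Z'}x}\le10\delta .$$
\item[(iii)] There is a polynomial $r$ such that, whenever $\norm{T'-T_+}\le\veps_+$,
$$\norm{r(T')x-\tilde e}\le10\delta+(\norm{p(T)}_e+2)\norm{x-P_Fx}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Decrease $\veps$ so that $\norm{p(T')-p(T_0)}\le\delta$ whenever $p\in\cP$ and $\norm{T'-T_0}\le\veps$. Enlarge $F_1$ so that it contains $F$ and
\begin{equation}\label{tail}
\norm{p(T_0)(I-P_{F_1})}\le\norm{p(T)}_e+1\qquad(p\in\cP).
\end{equation}
We modify $T_0$ in several steps, and we write $S$ for the current operator. Each modification can be made arbitrarily small, and we keep their total below $\veps/2$.

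\emph{Step 1: the slots.}
By Lemma \ref{enlarge}(a), enlarge $F$ to $F\oplus E_1\supseteq F_1$. By Lemmas \ref{enlarge}(b) and \ref{slot}, adjoin the slots, with $W$ acting on each. We may assume $\norm{W}\le2$, so that $\sigma(W)\subseteq\Omega$. Let $V=E_1\oplus U_1\oplus\dots\oplus U_k$. Then
$$S_{F\oplus V}=\begin{pmatrix}N&0\\C&S_V\end{pmatrix},\qquad\ran C\subseteq E_1 .$$
The subspaces $G_0=E_1\oplus O_1\oplus\dots\oplus O_k$ and $G_j=G_0+U_1+\dots+U_j$ are invariant for $S_V$. The map $\Gamma=\kappa_1:F\to V$ satisfies $\ran(S_V\Gamma-\Gamma N)\subseteq G_0$.

\emph{Step 2: leaving the spectrum.}
Choose $\lambda'=t\lambda$ with $t>1$ close to $1$, so that
\begin{equation}\label{segment}
\abs{p}\le\delta/(1+2\norm{\iota})\quad\text{on }[\lambda,\lambda']\qquad(p\in\cP).
\end{equation}
We shall adjoin diagonal matrices with some entries on this segment. Such an entry is first adjoined as $\lambda$, by Lemma \ref{enlarge}(b), and is then changed. For a whole block this costs at most $\abs{\lambda'-\lambda}$ in norm.

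Apply Lemma \ref{move} to $S_V$ and the $G_j$, with $\Sigma=\Omega\cup[\lambda,\lambda']$ and $\tau=\lambda'$. It gives a block $Z$, a diagonal matrix $\Delta_0$, subspaces $G_j'$, and a Jordan block $S'$ on $B=V\oplus Z$. Adjoin $Z$, put $F'=F\oplus B$, and change the compression to
$$S_{F'}=\begin{pmatrix}N&0\\C'&S'\end{pmatrix},\qquad C'=C+(S'-S_V\oplus\Delta_0)\Gamma .$$
Since $\lambda'\ne0$, the equation $S'\Gamma'-\Gamma'N=C'$ has a unique solution $\Gamma':F\to B$. The Riesz projection of $S_{F'}$ at $\lambda'$ is $v+b\mapsto b+\Gamma'v$. The operator
$$C'-(S'\Gamma-\Gamma N)=C-(S_V\Gamma-\Gamma N)$$
has range in the invariant subspace $G_0'$. Solving the same equation in $G_0'$, we obtain
\begin{equation}\label{gamma}
\ran(\Gamma'-\Gamma)\subseteq G_0' .
\end{equation}

\emph{Step 3: an invariant subspace containing $F'$.}
In case (B) the space $F'$ is already invariant, and we put $E=E_*=\{0\}$.

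In case (H) let $R=S|_{F'^\perp}$. Lemma \ref{enlarge} applies with $R^*$ in place of $T$, and a section of $R^*$ gives an invariant subspace for $R$. Start from the zero subspace and use part (a). Then use Lemma \ref{move} and part (b) as in Step 2. After a small change of $R$, we get a finite dimensional $R$-invariant subspace $E\supseteq(I-P_{F'})SF'$, which we may take non-zero, such that $R|_E$ is a Jordan block at $\lambda'$ and the compression of $R$ to $F'^\perp\ominus E$ has spectrum $\Omega$.

Let $b_0$ be an eigenvector of $S'$, and let $g$ be cyclic for $R|_E$. Add to $S$ a small multiple of $x\mapsto\langle x,b_0\rangle g$, so that $P_ESb_0\notin(R-\lambda')E$. Then $S|_{B\oplus E}$ has a one dimensional eigenspace. Let $E_*$ be the Riesz subspace of $R^*$ at $\bar\lambda'$.

In both cases put $F''=F'\oplus E_*$. We now have the following situation. The space $F'\oplus E$ is invariant for $S$, and $\sigma(S)=\Omega\cup\{\lambda'\}$. The Riesz projection $Q$ of $S$ at $\lambda'$ has range $B\oplus E$, and $S$ is a Jordan block on this range. Also $F''^\perp=F'^\perp\cap\ker Q$. Hence $(S,F'')$ is a section, and $P_{F''}$ maps $E$ bijectively onto $E_*$. For the rest of the proof, $S$ denotes this operator.

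\emph{Step 4: the polynomials.}
The subspace $M_j=G_{j-1}'\oplus E$ is invariant for $S$, and $\ell_j$ vanishes on it. We have $P_{F'}Qx=P_Bx+\Gamma'P_Fx$. So \eqref{gamma} gives
\begin{equation}\label{key}
\ell_jQx=\xi_j(x),\qquad\Gamma'v-\kappa_j(v)\in G_{j-1}'\qquad(x\in X,\ v\in F).
\end{equation}
If $j$ is active for $x$, then $Qx\notin M_j$. By \eqref{chain}, every $b\in M_j$ then equals $q(S)Qx$ for some $q$ with $q(\lambda')=0$. We need three such vectors $b$.

For (i), let $b_1=Qe-\kappa_j(e)$, which lies in $M_j$ by \eqref{key}.

For (ii) and (iii), put
$$p^\flat=p-p(\lambda'),\qquad e^\flat=p^\flat(N)P_Fx,\qquad w=p^\flat(S)(I-Q)x .$$
Then $P_{F'}w=e^\flat-\Gamma'e^\flat$. By \eqref{key}, and since $P_{F''}E=E_*$, there is $b_2\in M_j$ with
\begin{equation}\label{b2}
P_{F''}(w+b_2)=e^\flat-\kappa_j(e^\flat).
\end{equation}
Let $u=x-P_{F'\oplus E}x$. Then $Qu\in E$, so $w-p^\flat(S)u$ lies in the invariant subspace $F'\oplus E$. Its component in $F'$ is $P_{F'}w$. Hence there is $b_3\in M_j$ with
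\begin{equation}\label{b3}
w+b_3=e^\flat-\kappa_j(e^\flat)+p^\flat(S)u .
\end{equation}
By \eqref{segment} and \eqref{tail},
\begin{equation}\label{errors}
\norm{e^\flat-\kappa_j(e^\flat)-\tilde e}\le\delta,\qquad\norm{p^\flat(S)u}\le(\norm{p(T)}_e+2)\norm{x-P_Fx}.
\end{equation}

The vectors $Qx,b_1,b_2,b_3$ are bounded independently of $x,e,p,j$. They lie in the finite dimensional space $\ran Q$, and $\norm{\ell_jQx}_1\ge\eta$. By compactness there is one finite set $\cQ$ of polynomials vanishing at $\lambda'$ such that, in all cases, we can find $q_i\in\cQ$ with
$$\norm{q_i(S)Qx-b_i}\le\delta\qquad(i=1,2,3).$$

Apply Lemma \ref{poly}, with $m=\dim\ran Q$, to the finitely many polynomials $q$ and $q-p^\flat$, where $q\in\cQ$ and $p\in\cP$. Fix $n$ so that the errors in (a), (b) and (c) are all at most $\delta$. Part (c) is needed only in case (H). There we choose $s$ and $C$ so that every operator $R_1$ close enough to $S|_{F''^\perp}$ satisfies $\norm{R_1}\le C$ and $\norm{R_1^k}\le Cs^k$ for all $k$. Put
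$$r_1=q_1^{[n]},\qquad r_i=p^\flat+(q_i-p^\flat)^{[n]}\quad(i=2,3).$$
These polynomials range over a finite set, and
\begin{equation}\label{ri}
\norm{r_1(S)x-b_1}\le2\delta,\qquad\norm{r_i(S)x-(w+b_i)}\le2\delta\quad(i=2,3).
\end{equation}

\emph{Step 5: returning along the arc.}
Let $B''=B\oplus E_*$. Apply Lemma \ref{move} to the restriction of $S_{F''}$ to $B''$, with $\Sigma=\gamma\cup[\lambda,\lambda']$ and $\tau=0$. It gives a block $Z'$, a diagonal matrix $\Delta$, and a Jordan block $S''$ at $0$ on $B''\oplus Z'$. Adjoin $Z'$, and put $F_+=F''\oplus Z'$. Let $S_1$ be the operator given by Lemma \ref{enlarge}(b). Let $S_2$ be the operator obtained from $S_1$ by changing the entries that belong on the segment. Thus $(S_2)_{F_+}=S_{F''}\oplus\Delta$.

On $F_+=F\oplus(B''\oplus Z')$ define $\Psi(v+b)=v+b+P_{F''}Qv$. It conjugates $(S_2)_{F_+}$ to the direct sum of $N$ and the restriction to $B''\oplus Z'$. Choose a Jordan basis for $S''$. Let $C_0$ send its eigenvector to a cyclic vector of $N$, and its other vectors to $0$. Define $T_+$ from $S_2$ by changing the compression to
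$$(T_+)_{F_+}=\Psi^{-1}\begin{pmatrix}N&\theta C_0\\0&S''\end{pmatrix}\Psi,\qquad\theta>0.$$
This is a Jordan block at $0$.

By rescaling the Jordan basis, choose a bijection $Y'$ from $B''\oplus Z'$ onto some $\ell_1^{d'}$ such that $\norm{Y'}$ and $\abs{Y'S''Y'^{-1}}$ are very small. Then take $\theta$ very small. The map $Y_+=(Y\oplus Y')\Psi$ has the required properties.

The quantities $\norm{S_1-S}$, $\norm{T_+-S_2}$ and $\veps_+<\veps/2$ are chosen after Step 4. We make them so small that, for each polynomial of Step 4, the changes they cause in its value total at most $\delta$ in norm. We cannot do this for $\norm{S_2-S_1}$, which is handled in the proof of (iii).

\emph{Proof of \textup{(i)}.}
Since $P_{F''}Qx\ne0$, the vector $P_{F_+}x$ lies outside the invariant subspace $\Psi^{-1}F$. By \eqref{chain}, there is a polynomial $r_0$ with $r_0(0)=0$ and
$$\norm{P_{F_+}r_0(T_+)x-(e-P_{F''}Qe)}\le\delta .$$
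By compactness, $r_0$ can be taken from a fixed finite set. By \eqref{ri} and $\norm{r_1(\Delta)}\le\delta$, the vector $P_{F_+}r_1(T_+)x$ is within $4\delta$ of $P_{F''}Qe-\kappa_j(e)$. So $P_{F_+}(r_0+r_1)(T_+)x$ is within $5\delta$ of $\tilde e$. Since $\abs{r_1(0)}\le\delta$, Lemma \ref{poly}(d) gives the desired $p_+$, congruent to $r_0+r_1$ modulo $z^{\dim F_+}$.

\emph{Proof of \textup{(ii)}.}
Take $p_+=r_2-r_2(\lambda)$. With $c=(q_2-p^\flat)^{[n]}$, we have $p_+-p=c-c(\lambda)$ and $\abs{r_2(\lambda)}\le2\delta$. Now $\abs{c}\le\delta$ on $\gamma\cup[\lambda,\lambda']$. Also $\norm{c(T)}_e=\norm{c(S)}_e\le\delta$, because $Q$ has finite rank. Together with \eqref{segment}, this gives the first three estimates. The last one follows from \eqref{b2}, \eqref{errors}, \eqref{ri} and $(S_2)_{F_+}=S_{F''}\oplus\Delta$.

We let $\cP_+$ be the finite set of all polynomials $p_+$ obtained in (i) and (ii).

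\emph{Proof of \textup{(iii)}.}
Take $r=r_3=p^\flat+c$, where now $c=(q_3-p^\flat)^{[n]}$. The operators $S_1$ and $S_2$ agree on $Z'^\perp$, which is invariant for both. Hence
$$\norm{c(S_2)-c(S_1)}\le\norm{c(S_2)P_{Z'}}+\norm{c(S_1)P_{Z'}}\le2\delta .$$
In case (B), the last inequality comes from Lemma \ref{poly}(a). In case (H), it comes from Lemma \ref{poly}(c) applied to the restrictions of $S_1$ and $S_2$ to $F''^\perp=Z'\oplus F_+^\perp$. So $\norm{c(T')-c(S)}\le3\delta$. By the choice of $\veps$, we also have $\norm{p^\flat(T')-p^\flat(S)}\le2\delta$. Now (iii) follows from \eqref{b3}, \eqref{errors} and \eqref{ri}.
\end{proof}

Each step loses the vector $\kappa_j(e)$. The losses need not be summable in norm. We control them by showing that their sum is, up to a small error, a bounded operator applied to a tail of $x$.

\begin{theorem}\label{general}
In both cases \textup{(H)} and \textup{(B)}, for every $\veps>0$ there is a compact $K$ with $\norm{K}<\veps$ such that $T+K$ is transitive.
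\end{theorem}

\begin{proof}
Lemma \ref{enlarge}(b), applied to $(T,\{0\})$ and the $1\times1$ zero matrix, gives a first stage with no polynomials. Apply Proposition \ref{step} repeatedly to obtain stages $(T_i,F_i,Y_i,\cP_i)$ for $i\ge1$. At step $i$ use the tolerance $\delta_i=10^{-i}$, and include the $i$-th basis vector of $X$ in $F_{i+1}$. Then $P_i=P_{F_i}$ tends to $I$ strongly. Take the perturbations so small that $T_i$ converges to an operator $T+K$ with $\norm{K}<\veps$, and that $T+K$ can serve as $T'$ in part (iii) at every step. The operator $K$ is compact.

Let $x$ be a unit vector, and let $\mathcal M$ be the closed $(T+K)$-invariant subspace that it generates. It is enough to show that $\mathcal M$ contains every unit vector $e\in\bigcup_iF_i$.

For large $i$ we have $Y_iP_ix\ne0$, and the coordinates of this vector do not change at later stages. So there are a coordinate functional $f$ and a number $a$, with $0<\abs{a}\le1$, such that $f(Y_iP_ix)=a$ for all large $i$. At step $i$, Lemma \ref{slot} with $Lv=f(v)e_1$ gives $\abs{f(\ell_1x)}\le8\norm{x-P_ix}$. Hence $f(\xi_1(x))\to a$, and the first slot is active for $x$ at every late step. Let $j=j(i)$ be the largest active index at step $i$, and write $\kappa^{(i)}$ for the corresponding map $\kappa_j$.

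Claim: if $i$ is large and $v\in F_i$ with $\norm{v}\le2$, there is a matrix $R_i$ on the slots of step $i$ such that
$$\norm{R_i}_\sharp\le48/\abs{a},\qquad\norm{\kappa^{(i)}(v)+R_ix}\le\delta_i/\abs{a}.$$

If $j=k$, then $R_i=0$ works by the choice of $k$. Otherwise let $Ly=a^{-1}f(y)Y_iv$. Then $\abs{L}\le2/\abs{a}$ and $LY_iP_ix=Y_iv$. Put
$$R_i=2\iota_jL\ell_{j+1}+\sum_{s>j}\iota_sL\ell_s .$$
By Lemma \ref{slot} and \eqref{sharp}, $\norm{R_i}_\sharp\le24\abs{L}$. Moreover
$$\kappa^{(i)}(v)+R_ix=2\iota_jL\xi_{j+1}(x)+\sum_{s>j}\iota_sL\xi_s(x).$$
No $s>j$ is active, so the right side has norm at most $2k\norm{\iota}\abs{L}\eta\le\delta_i/\abs{a}$. This proves the Claim.

Put
$$\alpha_n=\Bigl(\frac{48}{\abs{a}}+3\Bigr)\norm{x-P_nx}+2\Bigl(10+\frac1{\abs{a}}\Bigr)\delta_n .$$
Fix $n$ so large that $e\in F_n$, $\alpha_n<1$, and the Claim holds for all $i\ge n$. Let $v_n=e$. Part (i) of Proposition \ref{step} gives a polynomial $p_{n+1}\in\cP_{n+1}$. For $i>n$ put $v_i=P_i\,p_i(T_i)x$. As long as $\norm{v_i}\le2$, part (ii) gives $p_{i+1}\in\cP_{i+1}$. All these polynomials satisfy
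$$\norm{p_i}_\gamma\le2,\qquad\norm{p_i(T)}_e\le\Lambda:=\norm{p_{n+1}(T)}_e+1 .$$
By the Claim,
$$\norm{v_{i+1}-v_i-R_ix-D_ix}\le(10+1/\abs{a})\,\delta_i .$$
Here $D_n=0$, and for $i>n$ the operator $D_i$ is diagonal on the block $Z'$ of step $i$, with $\norm{D_i}\le3$.

The blocks used at step $i$ lie beyond $F_i$ and inside $F_{i+1}$. Hence every finite sum of the $R_i$ has norm at most $48/\abs{a}$, by \eqref{sharp}, and every finite sum of the $D_i$ has norm at most $3$. These sums vanish on $P_nx$. Therefore $\norm{v_{i+1}-e}\le\alpha_n<1$, and the induction never stops. The same estimate, without the last $D_i$, gives $\norm{v_i-\kappa^{(i)}(v_i)-e}\le\alpha_n$.

Part (iii) now yields, for every $i>n$,
$$\operatorname{dist}(e,\mathcal M)\le\alpha_n+10\delta_i+(\Lambda+2)\norm{x-P_ix}.$$
The constant $\Lambda$ depends on $n$ but not on $i$. Letting first $i\to\infty$ and then $n\to\infty$, we obtain $e\in\mathcal M$.
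\end{proof}

Theorem \ref{banach} is case (B) of Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{hilbert}]
If $T-z$ is semi-Fredholm of non-zero index, then so is $T+K-z$ for every compact $K$. Its kernel or its range is then a non-trivial invariant subspace.

Conversely, suppose that all indices vanish. Then $T-z$ is not semi-Fredholm for any $z\in\sigma_e(T)$. By Theorem \ref{apostol}, a compact perturbation makes $\sigma(T)=\sigma_e(T)$, and none is needed if this already holds. We are then in case (H), and Theorem \ref{general} applies.
\end{proof}

For approximation in norm alone, the restriction on the spectrum disappears.

\begin{corollary}
A diagonal operator on a complex Banach space with a subsymmetric basis is a norm limit of transitive operators if and only if its spectrum is connected.
\end{corollary}

\begin{proof}
A non-trivial Riesz projection persists under small perturbations, so the condition is necessary. If the spectrum is connected, cover it by finitely many closed discs of radius $\delta$ with centres in the spectrum. Their union is path connected. Each centre is a limit of a subsequence of the diagonal, so we can change the entries by at most $2\delta$ and make them dense in the union. Now apply Theorem \ref{banach}.
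\end{proof}

\end{document}
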